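\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newcommand{\Eb}{\mathbb E}\newcommand{\Rb}{\mathbb R}\newcommand{\Tb}{\mathbb T}\newcommand{\Zb}{\mathbb Z}
\newcommand{\Pc}{\mathcal P}\newcommand{\Uc}{\mathcal U}\newcommand{\Ec}{\mathcal E}\newcommand{\Hc}{\mathcal H}\newcommand{\Nc}{\mathcal N}\newcommand{\Bc}{\mathcal B}
\newcommand{\Mf}{\mathfrak M}\newcommand{\mf}{\mathfrak m}\newcommand{\hf}{\mathfrak h}
\newcommand{\st}{\mathsf t}\newcommand{\sx}{\mathsf x}\newcommand{\sR}{\mathsf R}
\theoremstyle{definition}
\newtheorem{mainthm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Euler equations with polynomially many collisions]{Euler equations from Newton's laws with polynomially many collisions and a vanishing generic field}
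\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the incompressible Euler equations from Newton's laws for a gas with a smooth repulsive potential of range $\varepsilon$, at collision rates up to $\varepsilon^{-a}$ for any $a<1$. The $N$ particles also feel one fixed generic external potential with coupling constant $N^{-p}$, where $p$ is arbitrarily large. The main step is a nonlinear Boltzmann--Gibbs principle, in which local equilibrium is produced by the instability of the collisions. It also gives the compressible Euler equations under an a priori moment bound.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Hilbert's sixth problem and the collision rate}
Hilbert asked for a derivation of continuum mechanics from the motion of atoms. For $N$ particles with interaction range $\varepsilon$ on the unit torus $\Tb^d$, the relevant parameters are the \emph{collision rate} and the \emph{volume fraction},
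\[\alpha=N\varepsilon^{d-1},\qquad \phi=N\varepsilon^d=\alpha\varepsilon .\]
The gas is expected to obey the Euler equations of an ideal gas throughout the range $1\ll\alpha\ll\varepsilon^{-1}$. There are two rigorous approaches to this question, which are compared in \cite{PS26}.

The first goes through the Boltzmann equation. Lanford \cite{Lan75} derived this equation for short times, and Deng, Hani and Ma \cite{DHM24} did so on the whole lifespan of a regular solution; see \cite{BGSS26} for a survey, and \cite{DJW26,OAI26} for short-range potentials. In \cite{DHM25}, Deng, Hani and Ma combined their method with the hydrodynamic limits of the Boltzmann equation, and obtained the fluid equations from hard spheres. Their theorem requires
\begin{equation}\label{eq.loglog}\alpha\ll(\log|\log\varepsilon|)^{1/2},\end{equation}
and they point out that this bound appears hard to improve by their method.

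The second approach, which goes back to Morrey \cite{Mor55}, is to prove local equilibrium directly. Using Yau's relative entropy method \cite{Yau91}, Olla, Varadhan and Yau \cite{OVY93} derived the Euler equations at fixed density, after modifying the kinetic energy and adding a noise; see also \cite{FFL94,LO96}. Their noise is weak on the microscopic scale, but by itself it randomizes the velocities in a vanishing macroscopic time. In a related direction, \cite{CLO} derives the heat equation for an oscillator chain driven by a chaotic external force.

Borel \cite{Bor14} observed that collisions amplify any outside influence, even that of a small mass on a distant star, until it changes the molecular trajectories completely. In this paper we turn this observation into a proof of local equilibrium. The outside influence is a fixed generic potential whose total impulse on a particle is $O(N^{-p})$, with $p$ as large as we like. In return, \eqref{eq.loglog} is replaced by $\alpha\le\varepsilon^{-a}$ for any $a<1$. The results are as follows.
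\begin{itemize}
\item \textbf{Theorem \ref{th.1}: the Boltzmann--Gibbs principle.} Time-averaged non-hydrodynamic currents are bounded \emph{linearly} by the relative entropy with respect to a local Maxwellian.
\item \textbf{Theorem \ref{th.2}: the incompressible Euler equations.} For almost every external potential, and outside a set of initial data of exponentially small probability, the rescaled momentum field follows the incompressible Euler equations up to an error of the order of the Mach number. No a priori bound is assumed.
\item \textbf{Theorem \ref{th.3}: the compressible Euler equations.} These hold until the solution loses smoothness, provided that the gas satisfies an a priori moment bound.
\end{itemize}

\subsection{From Newton to local equilibrium}
Fix $d\ge2$, an integer $k\ge2$, and real numbers $p\ge2$ and $\gamma>0$.

\begin{definition}[The dynamics]\label{def.dyn}\leavevmode
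\begin{enumerate}
\item \emph{The pair potential.} The function $\Phi\in C^\infty(\Rb^d)$ is radial, nonincreasing in $|x|$ and supported in the unit ball, with $\Phi(0)>0$.
\item \emph{The external potential.} Fix $\vartheta\in C_c^\infty(0,1)$ with integral $1$, and $\varphi\in C_c^\infty(B(0,1))$ equal to $1$ on $B(0,1/2)$. Let $G_j\subset\Tb^d$ be the grid of mesh $2^{-j}/(4d)$, and set
\begin{equation}\label{eq.W}
W(t,x)=\sum_{j\ge2}2^{-(2k+1)j}\sum_{m\in\Zb}\sum_{c\in G_j}\vartheta(4^jt-m)\,\varphi(2^j(x-c))\;\xi_{j,m,c}\cdot(x-c).
\end{equation}
For coefficients $\xi_{j,m,c}\in[-1,1]^d$, this series is bounded in $C^k(\Rb\times\Tb^d)$. ``Almost every $W$'' refers to independent uniform coefficients. The function $W$ does not depend on $N$.
\item \emph{Newton's equations.} The configuration $Z(t)=(x_i(t),v_i(t))_{i\le\Nc}$ evolves by
\begin{equation}\label{eq.newton}
\dot x_i=v_i,\qquad \dot v_i=-\frac1\varepsilon\sum_{j\ne i}\nabla\Phi\Big(\frac{x_i-x_j}\varepsilon\Big)-N^{-p}\nabla W(t,x_i).
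\end{equation}
We write $\Uc=\sum_{i<j}\Phi((x_i-x_j)/\varepsilon)$ and $\Ec=\Uc+\frac12\sum_i|v_i|^2$. The number of other particles within distance $\varepsilon$ of $x_i$ is $n_i$.
\item \emph{The scaling.} We let $N\to\infty$ with $\varepsilon=\varepsilon(N)$ such that
\begin{equation}\label{eq.scaling}\alpha\to\infty,\qquad \phi\le N^{-\gamma}.\end{equation}
\end{enumerate}
\end{definition}
Every sequence with $1\ll\alpha\le\varepsilon^{-a}$ and $a<1$ satisfies \eqref{eq.scaling} for some $\gamma$. We fix an integer $K\ge2$ with
\begin{equation}\label{eq.K}\gamma K>p+2k+3.\end{equation}

\begin{definition}[The ensembles]\label{def.ens}\leavevmode
\begin{enumerate}
\item \emph{Reference laws.} For a local Maxwellian $\Mf=\rho(2\pi T)^{-d/2}e^{-|v-u|^2/(2T)}$, let $\Pc_\Mf$ be the law of $(\xi,Z)$ under which $\xi$ is uniform and $Z$ is an independent Poisson process of intensity $N\Mf\,dx\,dv$. We write $\Pc$ when $\rho=T=1$ and $u=0$.
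\item \emph{Admissible laws.} Let $H$ denote relative entropy. A sequence of laws $P$ of $(\xi,Z)$ is \textbf{admissible} if $H(P|\Pc)+\Eb\,\Uc=O(N)$. We denote by $P_t$ the law of $(\xi,Z(t))$ when $(\xi,Z(0))$ has law $P$.
\end{enumerate}
\end{definition}
We will often use the entropy inequality $\Eb_PG\le H(P|\Pc_\Mf)+\log\Eb_{\Pc_\Mf}e^G$. For $G=\sum_ig(x_i,v_i)$, the last term equals $N\int(e^g-1)\Mf$. If the total mass of $\Mf(t)$ is constant, Liouville's theorem gives
\begin{equation}\label{eq.liouville}
H(P_t|\Pc_{\Mf(t)})-H(P_0|\Pc_{\Mf(0)})=-\Eb\Big[\sum_i\log\Mf(s,x_i(s),v_i(s))\Big]_{s=0}^{s=t}.
\end{equation}
Since $|\dot\Ec|\le CN^{-p}(\Nc+\Ec)$, it follows that $P_t$ is admissible, locally uniformly in $t$, whenever $P$ is.

\begin{mainthm}\label{th.1}
Let $\Mf$ be a local Maxwellian whose parameters are continuous on $[t_1,t_2]\times\Tb^d$ and satisfy $A^{-1}\le\rho,T\le A$ and $|u|\le A$. Let $F(t,x,v)$ be continuous, with
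\[|F|\le1+|v|^2,\qquad \int F\,(1,v,|v|^2)\,\Mf\,dv=0 .\]
For an admissible sequence $P$, set $\delta=\limsup_N\sup_{t\in[t_1,t_2]}N^{-1}H(P_t|\Pc_{\Mf(t)})$. Then
\begin{equation}\label{eq.BG}
\limsup_{N\to\infty}\frac1N\Big|\Eb\int_{t_1}^{t_2}\sum_iF(t,x_i(t),v_i(t))\,dt\Big|\le C(t_2-t_1)\,\delta,
\end{equation}
where $C$ depends only on $(d,\Phi,K,A)$. The same holds along any subsequence.
\end{mainthm}

\begin{remark}
(1) The entropy inequality alone gives \eqref{eq.BG} with $\sqrt\delta$ in place of $\delta$. The linear bound is the dynamical input that the relative entropy method needs.

(2) We do not solve the problem for an isolated gas: the proof uses $W$. It also does not cover hard spheres or fixed density. In these respects our results and those of \cite{DHM25,OVY93} do not contain one another.
\end{remark}

\subsection{From Newton to Euler}
The next two theorems follow from Theorem \ref{th.1} and the bound
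\begin{equation}\label{eq.pairs}\Eb\sum_in_i\le C\,\Eb\,\Uc+o(N),\end{equation}
which holds uniformly over admissible laws by Lemma \ref{lem.short}. Their proofs follow \cite{Yau91,OVY93} and, for the low Mach number limit, the modulated entropy argument used for the Boltzmann equation in \cite{Sai03}.

\begin{mainthm}\label{th.2}
Let $(U,\varpi)$ be a smooth solution on $[0,S]\times\Tb^d$ of
\[\partial_sU+U\cdot\nabla U+\nabla\varpi=0,\qquad\operatorname{div}U=0.\]
For a Mach number $\mu\in(0,1]$, let $\mathbb P$ be the local Gibbs law proportional to $e^{-\Uc}\Pc_\Mf$, with $\rho=T=1$ and $u=\mu U(0,\cdot)$. There is a constant $C$, independent of $\mu$, with the following property. For every $s\in[0,S]$ and every continuous $\psi$ with $|\psi|\le1$, there is $c>0$ such that, for large $N$,
\begin{equation}\label{eq.th2}
\mathbb P\bigg(\Big|\frac1{\mu N}\sum_i\psi(x_i(s/\mu))\,v_i(s/\mu)-\int_{\Tb^d}\psi\,U(s)\,dx\Big|>C\mu\bigg)\le e^{-cN}.
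\end{equation}
For almost every fixed $W$, the same bound holds for large $N$, with $c/2$ in place of $c$, when only the initial configuration is random.
\end{mainthm}
In particular, the rescaled momentum field converges to $U$ if $N\to\infty$ and then $\mu\to0$.

\begin{proof}
Let $u(t,x)=\mu U(\mu t,x)$ and $q(t,x)=\mu^2\varpi(\mu t,x)$, where $\varpi$ has mean zero. Let $\Mf(t)$ have parameters $(1,u(t),1)$, and put
\[\Hc(t)=H(P_t|\Pc_{\Mf(t)})+\Eb\,\Uc(t).\]
We first consider any $P$ with $\Hc(0)=o(N)$. Write $c_i=v_i-u(t,x_i)$. By \eqref{eq.liouville}, \eqref{eq.newton} and the Euler equations,
\[
\Hc(t)-\Hc(0)=\Eb\Big[\sum_iq(\cdot,x_i)\Big]_0^t-\Eb\int_0^t\sum_i\Big((\partial_t+u\cdot\nabla)q+\nabla u:c_i\otimes c_i+O(\mu n_i)\Big)+o(N).
\]
Here $O(\mu n_i)$ comes from pairing opposite forces in $\sum_i\dot v_i\cdot u(x_i)$. The functions $\Hc/N$ are uniformly Lipschitz, so along a subsequence they converge uniformly to some $y$.

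The functions $q$ and $(\partial_t+u\cdot\nabla)q$ have mean zero and sizes $\mu^2$ and $\mu^3$. By the entropy inequality, the expectations of their sums over particles are at most $\frac12\Hc+CN\mu^4$ and $\mu\Hc+CN\mu^5$ in absolute value. Since $\nabla u$ is traceless and $O(\mu)$, Theorem \ref{th.1} applies to the quadratic term. We apply it on short time intervals and sum. Together with \eqref{eq.pairs}, this gives
\[y(t)\le C\mu^4+C\mu\int_0^ty\qquad(0\le t\le S/\mu),\]
and hence $y\le C\mu^4$. Now apply the entropy inequality to $\pm\mu^2\sum_i\psi(x_i)v_i$, one component at a time. It shows that the absolute value in \eqref{eq.th2} has expectation at most $C'\mu+o(1)$ under $P$.

Take $C=2C'$. If \eqref{eq.th2} fails for every $c$, the event has probability $e^{-o(N)}$ along a subsequence. Let $P$ be $\mathbb P$ conditioned on this event. By Jensen's inequality, $\Eb_{\Pc_\Mf}e^{-\Uc}\ge e^{-O(N\phi)}$, so $\Hc(0)=o(N)$. This contradicts the previous paragraph. The last assertion follows from Markov's inequality and the Borel--Cantelli lemma.
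\end{proof}

\begin{mainthm}\label{th.3}
Let $(\rho,u,T)$, with $\rho,T>0$, be a smooth solution on $[0,S]\times\Tb^d$ of the compressible Euler equations of a monatomic ideal gas. Equivalently, its Maxwellian satisfies $\int(1,v,|v|^2)(\partial_t+v\cdot\nabla_x)\Mf\,dv=0$. Assume that $H(P|\Pc_{\Mf(0)})+\Eb\,\Uc(0)=o(N)$, and that for some $c>0$
\begin{equation}\label{eq.moment}
\sup_N\sup_{t\le S}\frac1N\,\Eb\sum_i(1+n_i(t))\,e^{c|v_i(t)|}<\infty .
\end{equation}
Then $H(P_t|\Pc_{\Mf(t)})=o(N)$ uniformly in $t\le S$. In particular, the empirical mass, momentum and energy converge weakly, in probability, to those of the Euler solution.
\end{mainthm}
We do not prove \eqref{eq.moment}. It serves to control the cubic energy flux, for which \cite{OVY93} modifies the kinetic energy and \cite{NY03} assumes a high-velocity bound.

\begin{proof}
Let $\Hc$ be $H(P_t|\Pc_{\Mf(t)})$ plus the expected interaction energy, in which each pair is weighted by the mean of $1/T$ at its two positions. By \eqref{eq.liouville},
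\[\Hc'=-\Eb\sum_iF(t,x_i,v_i)+O\Big(\Eb\sum_in_i(1+|v_i|)\Big)+o(N),\qquad F=(\partial_t+v\cdot\nabla_x)\log\Mf .\]
The Euler equations say that $F$ is orthogonal to $1,v,|v|^2$ in $L^2(\Mf)$. Cut $F$ off continuously at $|v|\sim R$ and subtract the projection onto these functions. The result $F_R$ satisfies
\[|F_R|\le CR(1+|v|^2),\qquad |F-F_R|\le Ce^{-cR/2}e^{c|v|}.\]
By Theorem \ref{th.1}, \eqref{eq.pairs} and \eqref{eq.moment}, every uniform limit $y$ of $\Hc/N$ satisfies $y'\le CRy+Ce^{-cR/2}$ for all $R\ge1$. Letting $R\to\infty$ in Gronwall's inequality gives $y=0$ on an interval of fixed length, and we iterate. The convergence of the empirical fields follows from the entropy inequality.
\end{proof}

\subsection{Ideas of the proof}
The proof of Theorem \ref{th.1} uses neither a series expansion nor the Boltzmann equation.

\subsubsection{Amplification along chains}
Consider one particle that meets $n$ partners in succession, while the rest of the gas stays away from all of them. We call this a \emph{clear chain}. Each collision multiplies a perturbation by $\phi^{-1}$. If $n\ge K$, a tiny change in one coefficient of $W$ therefore changes the last impact parameter by an amount of order one, without affecting any particle outside the chain. Such a change can aim the chain at a new partner. Comparing the two outcomes gives molecular chaos for the next collision of a long clear chain.

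\subsubsection{Both directions of time}
This comparison requires the coefficients of $W$ in a time window to be nearly uniform, given the configuration at the start of the window. The total entropy is $O(N)$ and there are about $\alpha$ windows, so this holds for most windows. Pigeonholing the entropy in time is in the spirit of \cite{GPV88}.

The same argument applies when we condition on the \emph{end} of the window. Thus a collision in the middle of a very long chain is chaotic both forward and backward in time. Its partner's incoming and outgoing velocities are then both sampled from the local velocity distribution, and this forces that distribution to be Maxwellian.

\subsubsection{Obstruction and short windows}
Other particles may obstruct the modified chain. We have no information about the fine correlations of the gas, apart from the entropy bound. We show that this bound and velocity averaging \cite{GLPS88} make the obstructed fraction proportional to the length of the window. Velocity averaging was used for stochastic hard spheres in \cite{Rez04}, and decompositions into dynamical clusters appear in \cite{BGSS22}.

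To remove the error we shrink the window, so we need long chains to exist in arbitrarily short windows. In a window of fixed length, they exist outside a set of measure $O(\delta)$. Forward chaos then extends them by arbitrarily short flights. This exceptional set is the source of the right side of \eqref{eq.BG}.

\subsection{Plan for the rest of this paper}
Section \ref{sec.chains} defines chains and proves the amplification estimate. Section \ref{sec.static} collects the consequences of the entropy bound and constructs a local limit of the gas. Section \ref{sec.chaos} proves two-sided molecular chaos for long chains. Theorem \ref{th.1} is proved in Section \ref{sec.proof}.

\section{Chains}\label{sec.chains}

\subsection{Kinetic units}
We may assume that $\alpha$ is a power of $2$. This is achieved by multiplying $N$ by a factor in $[1,2)$ and dividing $\rho$ by it, and nothing below is sensitive to such factors.

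From now on, lengths and times are multiplied by $\alpha$. The torus has side $\alpha$, the interaction range is $\phi$, and the reference intensity is $\phi^{1-d}\Mf\,dx\,dv$. Note that $N=\alpha^d\phi^{1-d}$, so $\alpha^d=o(N)$ and $\phi,\varepsilon\ge N^{-1}$. The external force and its gradient are $O(\phi^2)$.

A \textbf{window} is an interval $J=[i2^{-l},(i+2)2^{-l}]$ with $i\in\Zb$ and $l\ge1$. A \textbf{line} $\ell=(x,v)$ is the path $t\mapsto x+tv$, always regarded as extended over the whole window. A free flight stays within $O(\phi^2)$ of each of its tangent lines, and we associate to it the tangent at its midpoint.

We use one layer of \eqref{eq.W}, namely the one with $\varepsilon/2<2^{-j}\le\varepsilon$. Its time step $\alpha4^{-j}$ is dyadic and is $o(\phi)$. Adding $h$ to one of its coefficients changes by $-\lambda h$ the velocity of a particle that stays where the corresponding bump equals $1$. Here $\lambda=N^{-p}2^{-(2k+3)j}$, and \eqref{eq.K} gives
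\begin{equation}\label{eq.lambda}\phi^n/\lambda\to0\qquad(n\ge K).\end{equation}

\subsection{Collisions and chains}
Consider two-body scattering with incoming velocities $v,w$ and impact parameter $b\perp g:=v-w$, measured in units of $\phi$. The outgoing velocities are
\[v'=v-\Delta,\qquad w'=w+\Delta,\qquad\text{with}\quad\Delta\cdot(v'-w)=0.\]
As $|g|\to\infty$, the function $|g|\Delta$ converges in $C^1$ to the gradient of $b\mapsto\int\Phi(b+sg/|g|)\,ds$. The Hessian of this function at $0$ is $\int\Phi'(|s|)|s|^{-1}ds<0$ times the identity. We can therefore fix $b_0$ and $g_0$ such that, for $|g|>g_0$:
\begin{itemize}
\item the collision lasts at most $3\phi/|g|$, and both velocities vary by at most $1/(10K)$ during it;
\item $b\mapsto\Delta$ is a diffeomorphism from $\{|b|<b_0\}$ onto a spherical cap.
\end{itemize}
A collision is \textbf{regular} if $|g|>g_0$ and $0<|b|<b_0$. Impact parameters are read in smooth local frames.

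By rotational symmetry, the time reversal and the inverse of a regular collision are regular. Scattering preserves $|g|\,dv\,dw\,db$. On regular collisions this measure has a positive continuous density in the variables $(v,\Delta,w)$, where $w$ ranges over the hyperplane $\Delta\cdot(v-\Delta-w)=0$.

\begin{definition}[Chains]\label{def.chain} Fix a window $J$.
\begin{enumerate}
\item \emph{Chains.} An \textbf{$n$-chain} consists of a line $\ell_0$ and triples $(t_m,w_m,b_m)_{1\le m\le n}$, with $t_1<\dots<t_n$ interior to $J$. A tagged point follows $\ell_{m-1}$, with velocity $v_{m-1}$, until time $t_m$. There it has a regular collision, with impact parameter $b_m$, with a partner of velocity $w_m$. It leaves along $\ell_m$. The partner arrives along a line $\ell_m^-$ and leaves along $\ell_m^+$ with velocity $w_m'$. Thus an $n$-chain has $3n+1$ lines, and a $0$-chain is a line.
\item \emph{The measure.} We set $d\mf_n=d\ell_0\prod_m|v_{m-1}-w_m|\,dt_m\,dw_m\,db_m$. This measure is invariant under time reversal.
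\item \emph{Regularity.} A chain is \textbf{regular} if its lines meet in $J$ only at the collision points through which they pass by construction, and
\begin{equation}\label{eq.transv}(v_m-w_m')\cdot(v_m-w_{m+1})\ne0\qquad(1\le m<n).\end{equation}
\item \emph{Realization.} A group of $n+1$ particles \textbf{realizes} a chain if its motion in isolation has exactly these $n$ binary encounters. The parameters are read from the initial state of the tagged particle and from the beginning of each encounter. The \textbf{entry data} of an encounter are the time, the tagged position and the two velocities at its beginning.
\item \emph{Clear chains.} Let $10\le r\le11$. A realized chain is \textbf{$r$-clear} if, throughout $J$, every other particle of the gas stays at distance more than $r\phi$ from the lines of all its $3n+1$ flights.
\end{enumerate}
\end{definition}
Regular chains form an open set of full $\mf_n$-measure. Indeed, given the earlier data, each of $w_m,w_m',v_m$ has an absolutely continuous law, while the lines that join a given point to a given line not containing it have velocities in a null set. The particles of a clear chain interact with no other particle. We only use $n=0$ and $n\ge K$, so a group realizes at most one chain.

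\begin{lemma}\label{lem.volume}
Consider the states, at the start of $J$, of $n+1$ particles that realize a chain in a given compact set of regular chains. Uniformly in $\xi$, the image of Lebesgue measure on these states is $(1+o(1))\phi^{(d-1)n}\mf_n$. Its image under the entry data of any one encounter has density $O(\phi^{(d-1)n})$ and bounded support.
\end{lemma}
\begin{proof}
Add the partners one at a time. Given the tagged trajectory, the flux of states that begin an encounter is $\phi^{d-1}|v_{m-1}-w_m|\,dt_m\,dw_m\,db_m$, and free motion in the field preserves volume. The actual lines converge to those of the chain, so by regularity there are no other encounters. For the second statement, start this parametrization from the chosen encounter and continue in both directions of time.
\end{proof}

\subsection{Amplification}
For a realized chain, let $\xi_*$ be the coefficient of our layer which belongs to the first time step in $J$ and to the grid point nearest to the initial position of the tagged particle. During this step the tagged particle stays where the bump equals $1$. If the chain is clear and regular, no other particle meets the support of the bump.

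\begin{lemma}\label{lem.amp}
Fix a regular $n$-chain $X_0$ with $n\ge K$, and a constant $C_1$. Let $\mathbb H$ be the hyperplane orthogonal to its first relative velocity. Consider particles that realize a chain near $X_0$, and replace $\xi_*$ by $\xi_*+h$, where $h\in\mathbb H$ and $|h|\le C_1\phi^n/\lambda$. Then, uniformly for large $N$:
\begin{enumerate}
\item The first $n-1$ encounters persist, and $D_hb_n=\lambda\phi^{-n}(L+o(1))$. The matrix $L$ is invertible, does not depend on $h$, and depends continuously on the chain.
\item The other parameters, and all the lines except $\ell_n$ and $\ell_n^+$, move by at most $C\phi|b_n(h)-b_n(0)|+O(\phi^2)$.
\item While the $n$-th collision stays near that of $X_0$, the lines $\ell_n,\ell_n^+$, as functions of $b_n$, are $C^1$-close to those given by two-body scattering.
\end{enumerate}
\end{lemma}
\begin{proof}
Let a dot denote a derivative in $h$. After the first time step, the tagged velocity has derivative $\dot v_0=-\lambda(1+o(1))\dot h$, and its position has derivative $o(\phi|\dot v_0|)$. A partner is unaffected until its encounter.

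Let $s_m$ be the duration of the flight before the $m$-th encounter, and let $\Pi_m$ be the projection orthogonal to $v_{m-1}-w_m$. If the derivative of the position at the start of this flight is $O(\phi|\dot v_{m-1}|)$, then
\[\phi\,\dot b_m=s_m\Pi_m\dot v_{m-1}+O(\phi|\dot v_{m-1}|).\]
The linearized flow through a collision is bounded in the variables $(x/\phi,v)$. Provided that $|\dot v_{m-1}|\le C\phi|\dot b_m|$, it follows that
\[\dot v_m=-D_b\Delta\,\dot b_m+O(\phi|\dot b_m|),\]
and that both outgoing positions have derivative $O(\phi|\dot b_m|)$.

The map $D_b\Delta$ is injective with range $(v_m-w'_m)^\perp$. By \eqref{eq.transv}, $\Pi_{m+1}$ is injective on this range, and $\Pi_1$ is injective on $\mathbb H$. Thus the two provisos propagate by induction, and
\[|\dot b_m|\asymp|\dot v_m|\asymp\lambda\phi^{-m}|\dot h|.\]
On the stated ball, the first $n-1$ collisions therefore change by $O(\phi)$. A continuity argument shows that the computation is valid on the whole ball. Multiplying the matrices gives (1), and integrating the derivative bounds gives (2). The last step of the recursion gives (3).
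\end{proof}

\section{Consequences of the entropy bound}\label{sec.static}

\subsection{Estimates in one window}
Here we consider an admissible law of the field and of the configuration at the start of a window. The entropy inequality shows that $\Nc/N$ is uniformly integrable, that $\Eb\,\Ec=O(N)$, and that for any event $B$
\begin{equation}\label{eq.event}P(B)\le\frac{H(P|\Pc)+\log2}{\log(1/\Pc(B))}.\end{equation}
The \emph{intensity} of a set of $n$-particle states is its measure under the $n$-fold product of the reference intensity. We use Mecke's formula \cite{LP18}: for a Poisson process, the expected sum of $G(\text{tuple},\text{other particles})$ over tuples of distinct particles is the integral of $\Eb\,G(\cdot,Z)$ against the intensity.

\begin{lemma}\label{lem.generic}
For every $n\ge0$ and $\epsilon>0$ there is $\epsilon'>0$, depending also on the admissibility bound, with the following property for large $N$. Divide the particles into three classes, and choose an index from a fixed set of at most $e^N$ elements, both in an arbitrary random way. Let $E$ be a set of $(n+1)$-particle states which is determined by $\xi$, the index, and the states in the first two classes. Then, with probability at least $1-\epsilon$, either $E$ has intensity greater than $\epsilon'N$, or the third class contains fewer than $\epsilon N$ disjoint tuples in $E$.
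\end{lemma}
\begin{proof}
Under $\Pc$, summing over all divisions amounts to taking three independent copies of the process and multiplying by $e^{2N}$. Let $i=\lceil\epsilon N\rceil$. By Mecke's formula, the conclusion fails for some division and index with $\Pc$-probability at most $e^{3N}(\epsilon'N)^i/i!$. Apply \eqref{eq.event}.
\end{proof}
By uniform integrability, if the expected intensity of $E$ is a small multiple of $N$, then so is the expected number of such tuples.

\begin{lemma}\label{lem.short}
The bound \eqref{eq.pairs} holds. Moreover, the expected number of particles that come within $12\phi$ of another particle during $J$ is at most $(\omega(|J|)+o(1))N$, where $\omega(s)\to0$ as $s\to0$.
\end{lemma}
\begin{proof}
Let $\Nc_*$ be the number of particles that have a neighbor within $12\phi$ at the start. By two-coloring a spanning forest, we can put half of them in the third class, so that each has a neighbor in the first class. The union of the balls of radius $12\phi$ around the first class has intensity $O(\phi\Nc)$. Lemma \ref{lem.generic} gives $\Eb\Nc_*=o(N)$. Now divide the torus into cubes so small that $\Phi\ge\Phi(0)/2$ for any pair in one cube. Cauchy--Schwarz gives $\sum_in_i\le C(\Uc+\Nc_*)$, which proves \eqref{eq.pairs}.

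Call a particle \emph{active} once it has come within $12\phi$ of another. The \emph{seeds} are the $\Nc_*$ initially active particles, together with one particle from each pair that becomes active together. The other active particles are \emph{attached}. There are at most $\Nc_*$ active particles plus twice the number of attached ones.

Order the attached particles by their activation times. Until its activation, each moves freely. It then approaches a trajectory determined by the seeds and the earlier attached particles. If $\Nc+\Ec\le MN$, the states that do so in time $dt$ have intensity at most $CMN\,dt$. Sum over the seed sets, which costs $e^N$, and integrate over the first $i$ attached particles in reverse order. The $\Pc$-probability that $\Nc+\Ec\le MN$ throughout $J$ and that there are $i$ attached particles is at most $e^N(CMN|J|)^i/i!$. We conclude by \eqref{eq.event}, taking $M$ large, $i=\lceil\epsilon N\rceil$, and then $|J|$ small.
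\end{proof}

Given a collection of particles, let $\chi(\ell)$ be the indicator that the line $\ell$ comes within $20\phi$ of one of them during $J$. Let $\chi_\sigma$ be its average over spatial translations by $B(0,\sigma)$. Let $\psi_\sigma$ be a continuous probability density on $B(0,3\sigma)$ that is at least $c\sigma^{-d}$ on $B(0,2\sigma)$. Define
\[f^N=\phi^{d-1}\sum_i\delta_{(x_i(t),v_i(t))}\,dt,\qquad
\Lambda^N_\sigma(x,v)=C_0\int_{t\in J}|v-w|\,\psi_\sigma(x+tv-y)\,f^N(dt,dy,dw).\]

\begin{lemma}\label{lem.cone}
(1) For a suitable $C_0=C_0(d)$, we have $8\chi_\sigma\le\Lambda_\sigma^N+o(1)$ locally uniformly. The error is $O(\phi^d\sigma^{-d})$ times the number of particles that start nearby.

(2) For entry data $a=(t,x,v,w)$, let $\ell(a,b)$ be the line through $(t,x)$ with either of the two outgoing velocities. If $\omega$ is continuous with compact support in the regular collisions, then
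\[\lim_{\sigma\to0}\ \sup_{|\chi|\le1}\ \Big\|\int\omega(a,b)\,(\chi-\chi_\sigma)(\ell(a,b))\,db\Big\|_{L^2(da)}=0 .\]
\end{lemma}
\begin{proof}
(1) For fixed $v$, the positions blocked by particle $i$ form a tube of radius $20\phi$ around the curve $x_i(t)-tv$. Its volume in $B(x,\sigma)$ is at most $C\phi^{d-1}$ times the length of the curve in $B(x,2\sigma)$, plus $C\phi^d$ if the curve starts there.

(2) This is velocity averaging \cite{GLPS88}. By uniform approximation we may separate the dependence of $\omega$ on $(t,x)$ and replace it by a cutoff. We may also cut $\chi$ off to bounded $x$. Fix $(v,w)$. The outgoing velocity is integrated against a measure $\nu$ with bounded density on a sphere. Dominate the time cutoff by $\Theta\ge0$ with $\widehat\Theta$ supported in $[-1,1]$. For each spatial frequency $\varkappa$, Schur's test gives
\[\int\Theta(t)\Big|\int G(v')e^{-it\varkappa\cdot v'}d\nu(v')\Big|^2dt\le C\sup_c|\nu|\{|\varkappa\cdot v'-c|\le1\}\int|G|^2d|\nu| .\]
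The supremum tends to zero as $|\varkappa|\to\infty$. On bounded frequencies, the multiplier taking $\chi$ to $\chi-\chi_\sigma$ tends to zero. Conclude by Plancherel's theorem and dominated convergence in $(v,w)$.
\end{proof}

\subsection{The local limit}\label{sec.limit}
We return to the setting of Theorem \ref{th.1}. Choose an integer time $\st\in[\alpha t_1,\alpha t_2]$ and an integer point $\sx$ of the torus, uniformly at random, and take $(\st,\sx)$ as the origin. We call $\sx$ a \textbf{box}. Expectations now include this choice. For each window $J$ and rational $r$, define a measure on the regular $n$-chains by
\[Q^{N,J,r}_n=\phi^{d-1}\sum_{r\text{-clear }n\text{-chains }Y}\delta_Y .\]

These measures and $f^N$ have bounded expected local mass. Along a subsequence they converge jointly in law, in the vague topology, together with $(\st/\alpha,\sx/\alpha)$. We write $Q_n^{J,r}$ and $f$ for the limits, and $\Mf_*(v)$ for the reference Maxwellian at the limiting macroscopic point. The energy bound ensures that first moments in velocity converge too.

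The measures $Q_n^{J,r}$ decrease in $r$. For each realization, choose $r_*\in(10,11)$ at which none of these countably many families jumps, and let $Q_n^J$ be the common one-sided limit. Finally, put
\[\Lambda^J(x,v)=C_0\int_J\int|v-w|\,f(t,x+tv,w)\,dw\,dt,\]
and let $\Lambda^J(Y)$ be the sum of $\Lambda^J$ over the lines of a chain $Y$.

\begin{proposition}\label{prop.limit}
Almost surely, $f$ has a density, and $Q_n^{J,r},Q_n^J$ have densities $q_n^{J,r},q_n^J$ with respect to $\mf_n$. Moreover:
\begin{enumerate}
\item The function $\hf(t,x)=\int\big(f\log(f/\Mf_*)-f+\Mf_*\big)dv$ satisfies $\Eb\int_D\hf\le\delta$ for every integer unit cube $D$ of space-time.
\item Let $J'\subset J$. Restrict $Q_n^J$ to chains whose last $n'$ collisions are interior to $J'$ and whose other collisions precede $J'$, and delete the latter. The resulting measure is at most $Q^{J'}_{n'}$.
\item Let $f_l(t,x,v)=q_0^J(x-tv,v)$, where $J\ni t$ is the dyadic interval of length $2^{-l}$. Then $f_l\uparrow f$ almost everywhere.
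\item Consider the chains with speeds at most $V$ that start in a unit cube. Among them, the set where $q_n^J=0$ and $\Lambda^J\le1/2$ has expected $\mf_n$-measure at most $C(n,V,A)\,\delta$.
\end{enumerate}
\end{proposition}
\begin{proof}
Choosing one of finitely many options in each box involves $e^{O(\alpha^d)}=e^{o(N)}$ possibilities. Conditioning on such choices therefore costs $o(N)$ in entropy.

For (1), take finitely many test functions $g$. In each box choose the one maximizing $\int g\,df^N-\int(e^g-1)\Mf$, and apply the entropy inequality at each time. Passing to the limit and enlarging the family proves (1), including the existence of the density of $f$.

For the chain measures, partition a compact set into small cells. In each box choose the union of cells of measure at most $\epsilon'$ that carries the most mass. Lemmas \ref{lem.volume} and \ref{lem.generic} bound its expected mass by a quantity that tends to zero with $\epsilon'$, independently of the partition. This proves absolute continuity.

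Statement (2) holds because, by regularity, the deleted partners stay at positive distance from the remaining lines during $J'$. The $O(\phi^2)$ change in the tangent lines is harmless by the choice of $r_*$. Statement (3) follows from (2) and Lemma \ref{lem.short}.

For (4), take finitely many disjoint small cells, compactly contained in the regular chains, and translate them to all boxes. Each cell is the product of a cube of initial positions and a set of the other parameters. Call a cell $D$ \emph{void} if it contains at most $\epsilon\phi^{1-d}\mf_n(D)$ chains that are $11$-clear, while at least a third of its chains would be $11$-clear if added to the configuration. Fix a union $\mathcal V$ of cells, put $\mathsf v=\phi^{1-d}\mf_n(\mathcal V)$, and let $B$ be the event that all its cells are void.

To a configuration in $B$, add $i=\lfloor c_2\mathsf v\rfloor$ chains from $\mathcal V$, one after another, keeping all of them clear. Each addition reduces the available intensity by a bounded amount, since the translations that bring two given lines within $15\phi$ have volume $O(\phi^{d-1})$. If $c_2$ is small, the available intensity thus stays above $c_1\mathsf v$, where $c_1=c_1(n,V,A)$. The original particles move as before, so the final configuration has at most $i+\epsilon\mathsf v$ clear chains in $\mathcal V$. Mecke's formula gives
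\[\Pc_{\Mf}(B)\,(c_1\mathsf v)^i\le(i+\epsilon\mathsf v)^i .\]
Taking $c_2,\epsilon\le c_1/6$ yields $\Pc_\Mf(B)\le e^{-i}$.

There are $e^{o(N)}$ sets $\mathcal V$. By the entropy inequality, the void cells have expected total measure at most $C\delta+o(1)$ per box. By Lemma \ref{lem.cone}(1), a cell is asymptotically void if the averages of $q_n^J$ and $\Lambda^J$ over it are less than $\epsilon$ and $3/5$ respectively. Shrink the cells and apply Lebesgue's differentiation theorem and Fatou's lemma.
\end{proof}

\section{Molecular chaos for long chains}\label{sec.chaos}
For a chain $Y$, let $Y^{\rm pre}$ and $Y^{\rm suf}$ be the chains obtained by deleting its last and its first collision, respectively.

\begin{proposition}\label{prop.chaos}
Almost surely, the following holds for every window $J$, every $n\ge K$, and almost every $(n+1)$-chain $Y$ with $\Lambda^J(Y)<1$. Each of the products
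\[q_n^J(Y^{\rm pre})\,q_0^J(\ell_{n+1}^-),\qquad q_n^J(Y^{\rm suf})\,q_0^J(\ell_1^+)\]
lies between $(1-\Lambda^J(Y))\,q^J_{n+1}(Y)$ and $(1-\Lambda^J(Y))^{-1}q^J_{n+1}(Y)$.
\end{proposition}

In this section we fix $J$ and omit it from the notation. We also fix $n\ge K$, rationals $10<r<r'<11$, a regular $(n+1)$-chain $Y_0$, and a sufficiently small $\eta>0$.

\subsection{Switches}
Choose a continuous function $\zeta(Y)=\zeta_1(Y)\zeta_2(b_{n+1})\ge0$ supported within $\eta$ of $Y_0$, where $\zeta_1$ does not depend on $b_{n+1}$ and $\zeta_2$ is a probability density. Choose also a continuous probability density $\zeta_0$ supported within $\eta$ of the $n$-th impact parameter of $Y_0$.

\begin{definition}[Switches]\label{def.switch}
A \textbf{switch} is a pair of states of the field and the gas, with the same configuration at the start of $J$, which are related as follows.
\begin{enumerate}
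\item In the \emph{short} state, $n+1$ particles form an $r$-clear $n$-chain $X$, and one further particle is an $r$-clear $0$-chain.
\item In the \emph{long} state, these particles form an $r$-clear $(n+1)$-chain $Y$, with the further particle as last partner.
\item The long state is obtained from the short one by the change $\xi_*\mapsto\xi_*+h$ of Lemma \ref{lem.amp}. Here $X_0=Y_0^{\rm pre}$, and $C_1$ is large enough for $b_n$ to reach all values near that of $X_0$.
\end{enumerate}
Both directions of the switch are given the rate
\[\zeta_0(b_n(X))\,\zeta(Y)\,\mathcal J\,dh,\]
where $\mathcal J=|\det D_hb_n|$ is evaluated in the short state. We write $\sR^+$ and $\sR^-$ for $\phi^{d-1}$ times the total rates of lengthening and of shortening in the box at the origin.
\end{definition}
All other particles have the same trajectories in the two states. The rates are reversible for the uniform law of the coefficients. By Lemma \ref{lem.amp}, each clear chain has bounded total rate.

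\begin{proposition}\label{prop.balance}
Assign to each box a number $\varsigma\in\{0,1\}$, as a function of the state in the window $\st+J$. We can couple this state to a modified one, with an admissible law and the same starting configuration, such that:
\begin{enumerate}
\item $\Eb[\varsigma(\sR^+-\sR^-)]\to0$, where the rates are evaluated in the modified state;
\item on compact sets, the measures $Q^N$, and the measures $(1+|v|)f^N$ restricted to $J$, differ between the two states by $o(1)$ in expected total variation.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\xi^\circ$ denote the coefficients of all the other layers, and $\xi_{\st}$ those of our layer in $\st+J$. Let $Z_\st$ be the configuration at the start of this window. Define
\[\theta_\st=\Eb\,H\big(\mathrm{Law}(\xi_\st\mid\xi^\circ,Z_\st)\,\big|\,\text{uniform}\big).\]
The windows $\st+J$ have disjoint interiors. Each $Z_\st$ is determined by the configuration at the start of the first window, by $\xi^\circ$, and by the earlier coefficients of our layer. Convexity and the chain rule for entropy therefore give
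\begin{equation}\label{eq.pigeon}\sum_\st\theta_\st\le CN.\end{equation}
Hence $\theta_\st$ is $O(N/\alpha)=o(N)$ on average. Conditioning also on all the numbers $\varsigma$ adds at most $\alpha^d\log2$. Let $\theta=o(N)$ be the resulting average.

Keeping $(\xi^\circ,Z_\st,\varsigma)$ fixed, run the jump process on $\xi_\st$ formed by the switches of all boxes with $\varsigma=1$. Its total rate is at most $C\Nc$. Let $\varrho$ be the conditional density at some time of this process. Let $\varrho',\varrho''$ be its values at the short and long ends of a switch, and let $d\mathfrak j$ be the rate times the uniform measure. The entropy decreases at a rate of at least
\[D=\int(\sqrt{\varrho'}-\sqrt{\varrho''})^2\,d\mathfrak j .\]
Choose $s_N\to0$ with $\theta/s_N=o(N)$, and stop the process at a uniform time in $[0,s_N]$. Then $\Eb D\le\theta/s_N$, and Cauchy--Schwarz gives
\[\Eb\Big|\int(\varrho'-\varrho'')\,d\mathfrak j\Big|\le C(N\,\Eb D)^{1/2}=o(N).\]
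This is (1). The modified law is admissible because the conditional entropy has decreased and $Z_\st$ is unchanged.

The expected number of jumps is $O(s_NN)=o(N)$. The particles involved in them have bounded speeds and never interact with the other particles, whose trajectories are unchanged. This proves (2) for $f^N$.

It remains to count the chains of unchanged particles that are clear in only one of the two states. In the other state, such a chain has a line within $11\phi$ of a changed particle. Apply Lemma \ref{lem.generic} in that state, with the changed particles as the first class. By Lemma \ref{lem.volume}, the chains that pass so close to them have expected intensity $o(N)$. Hence their expected number is $o(N)$.
\end{proof}

\subsection{The rates}
Given an $n$-chain $X$, form $Y$ by replacing $b_n$ and appending a collision. By \eqref{eq.transv}, the map $(b_n,t_{n+1},w_{n+1})\mapsto\ell_{n+1}^-$ is a diffeomorphism near $Y_0$. Write $\beta(X,\ell)$ and $t(X,\ell)$ for the first two components of its inverse. Define a continuous, compactly supported kernel $\kappa$ by
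\begin{equation}\label{eq.kappa}
\int\kappa(X,\ell)G(\ell)\,d\ell=\zeta_0(b_n(X))\int\zeta(Y)\,G(\ell_{n+1}^-)\,|v_n-w_{n+1}|\,db_n\,dt_{n+1}\,dw_{n+1}\,db_{n+1}.
\end{equation}
In particular, $\iint\kappa\,d\mf_n\,d\ell=\int\zeta\,d\mf_{n+1}$.

Let $\Gamma_m$ be the sum of $\min(\Lambda_\sigma^N,8)$ over the two lines $\ell_m,\ell_m^+$. Fix a second small scale $\sigma'$ and a smooth mollifier in $b_n$ at this scale. We define two error terms:
\begin{itemize}
\item $\bar\Lambda(Y)$ is the $\zeta_0$-average of $\Gamma_n$ over $b_n$;
\item $\bar\Lambda(X,\ell)$ is the mollification of $\Gamma_n$ evaluated at $b_n=\beta(X,\ell)$, plus the $\zeta_2$-average of $\Gamma_{n+1}$ over $b_{n+1}$.
\end{itemize}
Call a box \emph{sparse} if at most $M\phi^{1-d}$ particles start within a fixed large distance of it. An error is \emph{negligible} if, for each $M$, its expected absolute value on sparse boxes tends to zero as $N\to\infty$, then $\sigma\to0$, then $\sigma'\to0$.

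\begin{proposition}\label{prop.rates}
In the modified state of Proposition \ref{prop.balance}, up to negligible errors,
\begin{align}
\int\zeta\,(1-\bar\Lambda)\,dQ^{N,r'}_{n+1}&\le\sR^-\le\int\zeta\,dQ^{N,r}_{n+1},\label{eq.R-}\\
\iint\kappa\,(1-\bar\Lambda)\,dQ_n^{N,r'}dQ_0^{N,r'}&\le\sR^+\le\iint\kappa\,dQ_n^{N,r}dQ_0^{N,r}.\label{eq.R+}
\end{align}
\end{proposition}
\begin{proof}
\emph{Step 1: ignoring the other particles.} By Lemma \ref{lem.amp}, $\mathcal J\,dh=(1+o(1))\,db_n$. A chain $Y$ is therefore shortened at rate $\zeta(Y)+o(1)$, and the new $b_n$ has law $\zeta_0$.

Now take a chain $X$ and a free particle with initial state $\ell$. By Lemma \ref{lem.amp}(3), the vector $\phi b_{n+1}$ by which the tagged particle misses it is, as a function of $(b_n,\ell)$, $C^1$-close to the corresponding vector for straight lines. Changing variables from $b_n$ to $b_{n+1}$ shows that the pair switches at rate $\phi^{d-1}(\kappa(X,\ell)+o(1))$, and that $b_{n+1}$ has asymptotic law $\zeta_2$. This proves the upper bounds.

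We record one more consequence. Let $\beta^N(X,\ell)$ be the exact value of $b_n$ that produces the last impact parameter of $Y_0$. It is $C^1$-close in $\ell$ to $\beta(X,\ell)$. The other values of $b_{n+1}$ in the support of $\zeta_2$ change it by $O(\eta\phi)$.

\emph{Step 2: what can prevent a switch.} We start from $r'$-clear chains. By \eqref{eq.lambda}, the coefficient $\xi_*+h$ can leave its cube only if $\xi_*$ is within $o(1)$ of the boundary. Distinct chains use distinct coefficients. Under $\Pc$, given the configuration, the number of occupied cells with such a coefficient is binomial with success probability $o(1)$. By \eqref{eq.event}, these chains are negligible.

By Lemma \ref{lem.amp}(2), the old lines move by at most $C\eta\phi+O(\phi^2)<(r'-r)\phi$, so they remain $r$-clear. After a shortening, the released particle passes within $11\phi$ of the chain only for a set of $b_n$ of measure $o(1)$. The only remaining obstacle is that an outside particle blocks a new line. These are $\ell_n,\ell_n^+$ for a shortening, and $\ell_n,\ell_n^+,\ell_{n+1},\ell_{n+1}^+$ for a lengthening.

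Mark each connected component of the interaction graph in $J$ independently with probability $1/2$. Let $\chi$ be the indicator of Lemma \ref{lem.cone} for the unmarked particles. These particles move autonomously, so $\chi$ is determined by their initial states and $\xi$. For a given blocked switch, the probability that its participants are marked and a chosen blocker is unmarked is at least $1/8$. It therefore suffices to bound the sum of $8\chi$ over the new lines of switches with marked participants.

For small $\eta$, we may replace each new line by $\ell(a,b)$, where $a$ is the entry data of that collision at any one parameter value in the support. The replacement moves the line by less than $9\phi$, and $\chi$ is defined with radius $20\phi$.

\emph{Step 3: shortening.} We must estimate averages over $b$ of $\chi(\ell(a,b))$ with a fixed continuous weight. By Lemma \ref{lem.cone}(2), replacing $\chi$ by $\chi_\sigma$ changes such an average by a small amount, except for $a$ in an exceptional set $E$ whose measure tends to zero with $\sigma$. This set is determined by $\xi$ and the unmarked particles. By Lemmas \ref{lem.volume} and \ref{lem.generic}, the marked chains whose $n$-th entry data lie in $E$ are negligible. Lemma \ref{lem.cone}(1) now gives \eqref{eq.R-}.

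\emph{Step 4: lengthening, the lines $\ell_n,\ell_n^+$.} For a marked chain $X$, let $\chi_X(b)$ be the sum of $\chi$ over the two outgoing lines of its $n$-th collision at impact parameter $b$. We need the value of $\chi_X$ at the single point $\beta^N(X,\ell)$. Let $\chi_X^\circ$ be $\chi_X$ minus its mollification at scale $\sigma'$.

The mollified part is an average as in Step 3, with a weight in a compact family. It gives the first term of $\bar\Lambda(X,\ell)$. For the remainder, sum over the marked clear chains and set
\[\Psi(\ell)=\phi^{d-1}\sum_X\kappa(X,\ell)\,\chi_X^\circ(\beta^N(X,\ell)).\]
Expand $\int\Psi^2d\ell$ as a sum over pairs $X,X'$, and split each integral continuously according to whether $|t(X,\ell)-t(X',\ell)|$ is smaller or larger than $\epsilon$.

The first part is small as $N\to\infty$ and then $\epsilon\to0$. Indeed, $Q_n$ is absolutely continuous, and $t(X,\ell)$ has nonzero derivative under translations of $X$.

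In the second part, $\ell$ is determined by its two crossing points, because they occur at distinct times. Hence
\[\ell\longmapsto\big(t(X,\ell),\beta(X,\ell),t(X',\ell),\beta(X',\ell)\big)\]
is a diffeomorphism, and so is its $C^1$ perturbation with $\beta^N$. The weighted joint density $G$ of the two impact parameters therefore approaches a compact subset of $L^1$. The integral of $G\cdot(\chi_X^\circ\otimes\chi_{X'}^\circ)$ is bounded by a constant times the $L^1$ distance between $G$ and its mollification. This tends to zero with $\sigma'$.

Thus $\int\Psi^2d\ell$ is negligible, while $|\Psi|\le CM$ on sparse boxes. Apply Lemma \ref{lem.generic} to the set where $|\Psi|$ is not small. The first class consists of the unmarked particles, the second of the marked clear $n$-chains, and the third of the rest; sparseness is recorded in the index. It follows that $\phi^{d-1}\sum|\Psi(\ell)|$, summed over the marked free particles, is negligible.

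\emph{Step 5: lengthening, the lines $\ell_{n+1},\ell_{n+1}^+$.} These lines are averaged over $b_{n+1}$. As in Step 3, they give the second term of $\bar\Lambda(X,\ell)$, unless the entry data of the new collision lie in an exceptional set $E$ of small measure.

Let $\phi^{d-1}e(X,\ell)$ be the rate of switches with entry data in $E$, ignoring the other particles. For each fixed $h$, the second statement of Lemma \ref{lem.volume} still holds for the perturbed motion: the perturbation is piecewise volume preserving, with bounded multiplicity. Integrating in $h$ gives
\[\iint e(X,\ell)\,d\mf_n(X)\,d\ell\le C|E|.\]
By Lemma \ref{lem.generic}, the marked chains for which $\int e(X,\ell)\,d\ell$ is not small are negligible. After discarding them, the function $\phi^{d-1}\sum_Xe(X,\ell)$ is bounded and has small integral. A second application of Lemma \ref{lem.generic}, with the classes of Step 4, shows that its normalized sum over the marked free particles is negligible. This proves \eqref{eq.R+}.
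\end{proof}

\subsection{Proof of Proposition \ref{prop.chaos}}
Let $G^N$ be the left side of \eqref{eq.R+} minus the right side of \eqref{eq.R-}, evaluated in the original state. Put $\varsigma=1$ on the sparse boxes where $G^N>0$, and $\varsigma=0$ elsewhere. By Proposition \ref{prop.balance}(2), the value of $G^N$ on sparse boxes changes by $o(1)$ in the modified state. Propositions \ref{prop.balance}(1) and \ref{prop.rates} then show that the positive part of $G^N$ is negligible.

Pass to the limit in $N$, $\sigma$ and $\sigma'$, and let $M\to\infty$. The limits in $\sigma$ and $\sigma'$ are justified by absolute continuity. The same argument applies with the two rates exchanged. Almost surely, we obtain
\begin{align*}
\iint\kappa\,(1-\bar\Lambda)\,q_n^{r'}q_0^{r'}\,d\mf_n\,d\ell&\le\int\zeta\,q_{n+1}^r\,d\mf_{n+1},\\
\int\zeta\,(1-\bar\Lambda)\,q_{n+1}^{r'}\,d\mf_{n+1}&\le\iint\kappa\,q_n^rq_0^r\,d\mf_n\,d\ell,
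\end{align*}
where $\bar\Lambda$ is now formed from $\min(\Lambda^J,8)$, without mollification.

These inequalities hold simultaneously for a countable family of rescaled bumps with dense centers. Divide by $\int\zeta\,d\mf_{n+1}$ and let $\eta\to0$ around a chain $Y$. After this normalization, $\kappa$ is bounded by a constant times the uniform density on a ball of radius $O(\eta)$ in the variables $(X,\ell)$. For almost every $Y$, the relevant lines and subchains are Lebesgue points of the densities and of $\min(\Lambda^J,8)$, because the corresponding projections are submersions. Hence
\[(1-\Lambda^J(Y))\,q_n^{r'}(Y^{\rm pre})\,q_0^{r'}(\ell^-_{n+1})\le q_{n+1}^r(Y),\qquad
(1-\Lambda^J(Y))\,q_{n+1}^{r'}(Y)\le q_n^r(Y^{\rm pre})\,q_0^r(\ell^-_{n+1}).\]
Letting $r\uparrow r_*$ and $r'\downarrow r_*$ proves the statement for the first product.

For the second product, reverse time. The reversed field has the same form, and the law at the end of the last window is admissible. So \eqref{eq.pigeon} holds with conditioning at the ends of the windows. The notion of a clear chain, the measure $\mf_n$ and the function $\Lambda^J$ are invariant under reversal, and reversal exchanges the two products. \qed

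\section{Proof of Theorem \ref{th.1}}\label{sec.proof}
It suffices to work along a subsequence on which the left side of \eqref{eq.BG} converges and the local limit of Section \ref{sec.limit} exists. In Parts 1--4 we show that $f(t,x,\cdot)$ is Maxwellian outside a set of expected measure $O(\delta)$. Constants depend only on $(d,\Phi,K,A)$. Fix $v_*$ with $|v_*|=g_0+5$, and let $V=g_0+7$ and $\epsilon_1=1/(20K)$.

\medskip
\textbf{Part 1: good lines and good points.} Young's inequality gives
\begin{equation}\label{eq.young}\int(1+|v|^2)f\,dv\le C(1+\hf).\end{equation}
We can therefore fix a window length such that, for windows $J_0$ of this length and $|v|\le V$,
\[\Lambda^{J_0}(x,v)\le\frac{\epsilon_1}2+C\int_{J_0}\hf(t,x+tv)\,dt .\]
Call a line $\ell$ of speed at most $V$ \textbf{good} for $J_0$ if it satisfies the following conditions.
\begin{enumerate}
\item We have $\Lambda^{J_0}(\ell)\le\epsilon_1$ and $q_0^{J_0}(\ell)>0$.
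\item If its velocity lies in $B(\pm v_*,1)$, then it is the last tagged line of a set of $K$-chains of positive measure, which have all their collisions in the first half of $J_0$, have $q_K^{J_0}>0$, and have $\Lambda^{J_0}\le\epsilon_1$ on each line.
\end{enumerate}

The lines that start in a unit cube and are not good have expected measure $O(\delta)$. For (1), this follows from Chebyshev's inequality and Proposition \ref{prop.limit}(1),(4). For (2), parametrize the chains backward from $\ell$, with $w_m'\in B(0,1)$ and collisions in the first half of $J_0$. These fibers have measure bounded below, and speeds at most $V$. If (2) fails, almost the whole fiber consists of chains that either have a line with $\Lambda^{J_0}>\epsilon_1$ or lie in the set of Proposition \ref{prop.limit}(4). Such chains have expected measure $O(\delta)$.

Almost every time $t$ is interior to the second half of exactly one $J_0$. Let $\Bc(t,x)$ be the set of velocities in $B(0,V)$ whose line through $(t,x)$ is not good for this window. Call $(t,x)$ a \textbf{good point} if $|\Bc(t,x)|\le\epsilon_2$, where the constant $\epsilon_2$ is chosen in Part 3. The points of $[0,1]^{d+1}$ that are not good have expected measure $O(\delta)$.

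\medskip
\textbf{Part 2: chains in short windows.} Let $J$ be a window inside the second half of $J_0$. We claim that
\begin{equation}\label{eq.exist}
q_K^J(Y)>0\quad\text{for almost every $K$-chain $Y$ in $J$ with good lines and $v_0\in B(\pm v_*,1)$.}
\end{equation}
Indeed, precede $Y$ by one of the chains in condition (2) for $\ell_0$. The resulting $2K$-chain has $\Lambda^{J_0}\le(6K+1)\epsilon_1<1$, and $q_0^{J_0}>0$ on the incoming lines of its last $K$ partners. Applying Proposition \ref{prop.chaos} $K$ times shows that $q_{2K}^{J_0}$ is positive at almost every such chain. Now use Proposition \ref{prop.limit}(2).

\medskip
\textbf{Part 3: a functional equation.} Fix a good point $(t_0,x_0)$, and write $f_0=f(t_0,x_0,\cdot)$ and $\Bc=\Bc(t_0,x_0)$. After discarding a null set, we may assume that it is a Lebesgue point of $f$, with values in $L^1((1+|v|)dv)$, and of $\mathbf 1_{f>0}$, $\mathbf 1_\Bc$ and every $f_l$, with values in $L^1_{\rm loc}(dv)$. We may also assume that $f_l(t_0,x_0,\cdot)\uparrow f_0$, and that $f_0>0$ almost everywhere on $B(0,V)\setminus\Bc$.

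Let $J_l\ni t_0$ be the dyadic interval of length $2^{-l}$. Rescale space and time so that $J_l$ becomes $[0,1]$ and $x_0$ becomes the origin. As $l\to\infty$, the following hold in measure on bounded sets of rescaled lines $\ell=(x,v)$:
\begin{enumerate}
\item[(a)] $\Lambda^{J_l}(\ell)\to0$, because the window has length $2^{-l}$;
\item[(b)] $q_0^{J_l}(\ell)\to f_0(v)$, because $f_{l'}\le f_l\le f$ for $l'\le l$;
\item[(c)] $q_0^{J_l}(\ell)>0$ implies $f_0(v)>0$, because $f_l\le f$;
\item[(d)] $\ell$ is good if $v\in B(0,V)\setminus\Bc$.
\end{enumerate}

For $v\in B(\pm v_*,1/2)$, consider the $(K+1)$-chains with final tagged velocity $v$ and with all $w'_m\in B(0,1)$. Parametrize them backward. Every velocity of the chain other than $v$ has an absolutely continuous law, uniformly in $v$. Choose $\epsilon_2$ so small that, for every $v$, all these velocities avoid $\Bc$ on a set of positive measure. We call such chains \emph{heads}. By \eqref{eq.exist}, (a), (b), (d) and one application of Proposition \ref{prop.chaos}, we have $q_{K+1}^{J_l}>0$ on heads, outside a set of vanishing measure.

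Now take two regular collisions
\[(v,w)\to(v-\Delta,w+\Delta),\qquad(v,\tilde w)\to(v-\Delta,\tilde w+\Delta)\]
with the same $v$ and $\Delta$, and with $f_0(w),f_0(\tilde w)>0$. Precede both by the same head. Follow both by the same \emph{tail} of $K$ collisions, whose incoming partner velocities lie in $B(0,1)\setminus\Bc$. This gives two $(2K+2)$-chains $Y,\tilde Y$ that differ only in the middle partner.

Apply Proposition \ref{prop.chaos} repeatedly, deleting collisions from the end until only the head remains. Outside a set of vanishing measure, this shows that $q^{J_l}_{2K+2}$ is positive at $Y$ and $\tilde Y$, and that the ratio of the two values converges to $f_0(w)/f_0(\tilde w)$.

Next, delete collisions from the beginning until only the tail remains. This shows that $q_0^{J_l}$ is positive on the two outgoing middle lines, and that the same ratio equals $1+o(1)$ times the ratio of these two values. By (b) and (c), for almost every $(v,\Delta,w,\tilde w)$ as above,
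\begin{equation}\label{eq.FE}
f_0(w+\Delta)>0,\qquad f_0(w+\Delta)\,f_0(\tilde w)=f_0(\tilde w+\Delta)\,f_0(w).
\end{equation}
The first assertion does not involve $\tilde w$. It holds for almost every collision with $f_0(w)>0$, since $\tilde w$ can then be chosen in a set of positive measure.

\medskip
\textbf{Part 4: solving the equation.} Let $\mathcal O$ be the set of pairs $(w,w')$ arising from regular collisions whose two tagged velocities both lie in $B(v_*,1/2)$ or both lie in $B(-v_*,1/2)$. This set is open and symmetric. Every $w$ occurs in it, because $|w-v_*|$ or $|w+v_*|$ exceeds $g_0$. By \eqref{eq.FE}, the indicator of $\{f_0>0\}$ takes the same value at $w$ and $w'$ for almost every $(w,w')\in\mathcal O$. It is therefore locally constant up to null sets. Since $f_0\ne0$, it follows that $f_0>0$ almost everywhere.

Put $L=\log f_0$. For every $w_0$, there is $\Delta_0\ne0$ such that
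\begin{equation}\label{eq.rect}L(w)=L(w+\Delta)+L(w+e)-L(w+\Delta+e)\end{equation}
for almost every $w$ near $w_0$, $\Delta$ near $\Delta_0$, and small $e\perp\Delta$. When $(\Delta,e)$ is uniformly distributed in this set, each of $\Delta$, $e$ and $\Delta+e$ has an absolutely continuous law. Thus, for a large $M$ independent of $w$, all three terms on the right are bounded by $M$ with positive probability. So $L$ is locally essentially bounded.

Equation \eqref{eq.rect} survives mollification on a smaller neighborhood, so we may first take $L$ smooth. Letting $e\to0$ gives
\begin{equation}\label{eq.wedge}(\nabla L(w')-\nabla L(w))\wedge(w'-w)=0\end{equation}
for $w$ near $w_0$ and $w'$ near $w_0+\Delta_0$. Differentiate in $w$ along a vector $a$ and in $w'$ along a vector $b$. We get
\[D^2L(w)a\wedge b=a\wedge D^2L(w')b .\]
The right side does not depend on $w$, so $D^2L$ is a constant matrix $B$ near $w_0$. The part of \eqref{eq.wedge} that is quadratic in $w$ then gives $Bw\wedge w=0$, so $B$ is scalar.

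Removing the mollification, $L$ is locally, and hence globally, a linear combination of $1$, $w$ and $|w|^2$. As $f_0$ is integrable, it is a Maxwellian.

\medskip
\textbf{Part 5: conclusion.} By the entropy inequality, the particles with $|v_i|>R$ contribute at most $(t_2-t_1)(C\delta+Ce^{-cR^2})$ to the left side of \eqref{eq.BG}. Cut $F$ off at $|v|\sim R$, pass to the local limit, and let $R\to\infty$. It remains to prove that
\begin{equation}\label{eq.last}\Eb\int_{[0,1]^{d+1}}\Big|\int F_*f\,dv\Big|\,dx\,dt\le C\delta,\end{equation}
where $F_*(v)$ is $F$ at the limiting macroscopic point.

By \eqref{eq.young}, the integrand is always at most $C(1+\hf)$. The points that are not good thus contribute $O(\delta)$, by Part 1 and Proposition \ref{prop.limit}(1).

At almost every good point, $f$ is a Maxwellian. As a function of its parameters, $\int F_*f\,dv$ vanishes together with its first derivatives at $\Mf_*$, by the orthogonality assumption on $F$. Its second derivatives are bounded near $\Mf_*$, where $\hf$ is comparable to the squared distance between the parameters. Away from $\Mf_*$, the function $\hf$ is bounded below. In both cases the integrand is at most $C\hf$. Proposition \ref{prop.limit}(1) now gives \eqref{eq.last}, which completes the proof of Theorem \ref{th.1}. \qed

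\begin{thebibliography}{99}
\bibitem{BGSS22} T. Bodineau, I. Gallagher, L. Saint-Raymond and S. Simonella, Cluster expansion for a dilute hard sphere gas dynamics, \emph{J. Math. Phys.} 63 (2022).
\bibitem{BGSS26} T. Bodineau, I. Gallagher, L. Saint-Raymond and S. Simonella, Derivation of the Boltzmann equation from hard-sphere dynamics (after Y. Deng, Z. Hani, and X. Ma), S\'eminaire Bourbaki 1247, arXiv:2602.04407.
\bibitem{Bor14} \'E. Borel, \emph{Introduction g\'eom\'etrique \`a quelques th\'eories physiques}, Gauthier-Villars, 1914.
\bibitem{CLO} G. Canestrari, C. Liverani and S. Olla, Heat equation from a deterministic dynamics, \emph{Invent. Math.}
\bibitem{DHM24} Y. Deng, Z. Hani and X. Ma, Long time derivation of the Boltzmann equation from hard sphere dynamics, arXiv:2408.07818.
\bibitem{DHM25} Y. Deng, Z. Hani and X. Ma, Hilbert's sixth problem: derivation of fluid equations via Boltzmann's kinetic theory, arXiv:2503.01800.
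\bibitem{DJW26} Y. Deng, N. Jiang and Y. Wu, Long time derivation of the Boltzmann equation from dynamics of short-range potentials, arXiv:2611.20208.
\bibitem{FFL94} J. Fritz, T. Funaki and J. L. Lebowitz, Stationary states of random Hamiltonian systems, \emph{Probab. Theory Related Fields} 99 (1994).
\bibitem{GLPS88} F. Golse, P.-L. Lions, B. Perthame and R. Sentis, Regularity of the moments of the solution of a transport equation, \emph{J. Funct. Anal.} 76 (1988).
\bibitem{GPV88} M. Z. Guo, G. C. Papanicolaou and S. R. S. Varadhan, Nonlinear diffusion limit for a system with nearest neighbor interactions, \emph{Comm. Math. Phys.} 118 (1988).
\bibitem{Lan75} O. E. Lanford, Time evolution of large classical systems, \emph{Lecture Notes in Physics} 38, Springer, 1975.
\bibitem{LP18} G. Last and M. Penrose, \emph{Lectures on the Poisson Process}, Cambridge University Press, 2018.
\bibitem{LO96} C. Liverani and S. Olla, Ergodicity in infinite Hamiltonian systems with conservative noise, \emph{Probab. Theory Related Fields} 106 (1996).
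\bibitem{Mor55} C. B. Morrey, On the derivation of the equations of hydrodynamics from statistical mechanics, \emph{Comm. Pure Appl. Math.} 8 (1955).
\bibitem{NY03} B. Nachtergaele and H.-T. Yau, Derivation of the Euler equations from quantum dynamics, \emph{Comm. Math. Phys.} 243 (2003).
\bibitem{OVY93} S. Olla, S. R. S. Varadhan and H.-T. Yau, Hydrodynamical limit for a Hamiltonian system with weak noise, \emph{Comm. Math. Phys.} 155 (1993).
\bibitem{OAI26} OpenAI, The Boltzmann--Grad limit for stable radial potentials on regular kinetic intervals, preprint, 2026, github.com/openai/math.
\bibitem{PS26} M. Pulvirenti and S. Simonella, Some considerations on the fluid-dynamical limit of particle systems, arXiv:2609.18550.
\bibitem{Rez04} F. Rezakhanlou, Boltzmann--Grad limits for stochastic hard sphere models, \emph{Comm. Math. Phys.} 248 (2004).
\bibitem{Sai03} L. Saint-Raymond, Convergence of solutions to the Boltzmann equation in the incompressible Euler limit, \emph{Arch. Ration. Mech. Anal.} 166 (2003).
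\bibitem{Yau91} H.-T. Yau, Relative entropy and hydrodynamics of Ginzburg--Landau models, \emph{Lett. Math. Phys.} 22 (1991).
\end{thebibliography}

\end{document}
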